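\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}
\title{Sharp noise sensitivity of the directed landscape}
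\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Himwich and Parekh proved that the directed landscape is a black noise. We find the exact scale of this phenomenon. Cut time into slabs of width $1/N$ and resample each slab with probability $p_N$. Then every square-integrable observable is stable if $p_NN^{1/3}\to0$, and decorrelates if $p_NN^{1/3}\to\infty$. We also show that the Wiener chaos expansion of the KPZ height at time $N$ concentrates at order $N^{1/3}$, and that Brownian last passage times decorrelate as soon as the environment has evolved for a time much longer than $n^{-1/3}$. A by-product is that a slab of width $\epsilon$ explains a variance of order exactly $\epsilon^{4/3}$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Preface}
The directed landscape $\cL$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV} is the expected scaling limit of the growth, last passage and polymer models of the Kardar--Parisi--Zhang (KPZ) class. Its increments in time are independent, so it is a noise in the sense of Tsirelson and Vershik \cite{TsV}. Himwich and Parekh \cite[Theorem 1.10]{HP} proved that this noise is black. Concretely, if time is cut into slabs of width $1/N$ and each slab is resampled with a fixed probability $p>0$, then every observable decorrelates as $N\to\infty$. Their proof rests on the bound
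\begin{equation}\label{e:HP}
\Var\big(\E[F\mid\cF_{a,b}]\big)\le C(b-a)^{1+\varrho},\qquad \varrho<1/15,
\end{equation}
for products $F$ of values of $\cL_{0,1}$, and they suggested that $1/3$ is the optimal exponent. Ganguly, Ginsburg and Himwich \cite{GGH} have since shown that $\cL$ is a two-dimensional black noise. Blackness is a qualitative property, and it does not say how much noise is needed.

\begin{q}\label{q:1}
How small can $p=p_N$ be if every observable is still to decorrelate?
\end{q}

For critical planar percolation, this question was answered by Garban, Pete and Schramm \cite{GPS}. In the KPZ class, the sharp scale has been known for geodesics. Building on Chatterjee's theory \cite{Cha}, Ganguly and Hammond \cite{GH} showed that the geodesic of Brownian last passage percolation (LPP) of size $n$ loses its overlap at Ornstein--Uhlenbeck time $n^{-1/3+o(1)}$. Bhatia \cite{Bha} removed the $o(1)$ and obtained nontrivial subsequential limiting dynamics on $\cL$. For passage times, Ahlberg, Hillairet and Toropova \cite{AHT} proved noise sensitivity in geometric LPP by an argument of Benjamini--Kalai--Schramm type. The following problem is listed as open in both \cite{GGH} and \cite{Bha}.

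\begin{q}\label{q:2}
Do passage times decorrelate at dynamical times $s\gg n^{-1/3}$?
\end{q}

We answer Question \ref{q:1} in Theorem \ref{t:main} and Question \ref{q:2} in Theorem \ref{t:blpp}. We also prove two predictions of \cite{HP}, on the exponent in \eqref{e:HP} and on the chaos expansion of the KPZ equation.

\subsection{Background and Results}
\subsubsection{The directed landscape and the KPZ equation}
We write $\cL_{s,t}(x,y)$ for the landscape distance from $(x,s)$ to $(y,t)$, and $\cF_{a,b}$ for the $\sigma$-algebra generated by the $\cL_{s,t}$ with $a\le s<t\le b$. The \emph{KPZ sheet} is $\log Z_{s,t}(x,y)+(t-s)/12$, where $Z$ is the Green's function of $\partial_tZ=\frac14\partial_y^2Z+Z\xi$ and $\xi$ is space-time white noise.

The letter $\cH$ stands for either of these two fields. Put $[f]_E=\sup_Ef$ for the landscape and $[f]_E=\log\int_Ee^f$ for the KPZ sheet. Put also
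\[
\bar\cH_{s,t}(x,y)=\cH_{s,t}(x,y)+\frac{(x-y)^2}{t-s},\qquad
\cH^N_{s,t}(x,y)=N^{-1/3}\cH_{Ns,Nt}(N^{2/3}x,N^{2/3}y).
\]
We use the following known facts. Brownian motions have variance $2$ unless called standard.
\begin{enumerate}
\item[(P1)] We have $\cH_{s,u}(x,z)=[\cH_{s,t}(x,\cdot)+\cH_{t,u}(\cdot,z)]_\R$. Restrictions to disjoint time intervals are independent, and the law of $\bar\cH$ is invariant under translations and shears of space-time \cite{DOV,AJRS}. For the landscape, $\cH^N$ has the law of $\cL$. For the KPZ sheet, $\cH^N\to\cL$ in law, locally uniformly \cite{QS,Wu}.
\item[(P2)] For $x<x'$ and $y<y'$, the \emph{quadrangle} $\cH_{s,t}(x,y)+\cH_{s,t}(x',y')-\cH_{s,t}(x,y')-\cH_{s,t}(x',y)$ is nonnegative \cite{DOV,AJRS}. By (P1), its mean is $2(x'-x)(y'-y)/(t-s)$.
\item[(P3)] For $v\ge1$ we have $\PP(\sup_{[0,v^{2/3}]^2}|\bar\cH_{0,v}|>mv^{1/3})\le Ce^{-cm}$. See \cite{DOV} for the landscape. For the KPZ sheet, (P2) reduces this to the one-point and spatial bounds of \cite{CG,CGH}.
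\item[(P4)] If $B$ is an independent two-sided Brownian motion, then $y\mapsto[B+\cH_{0,t}(\cdot,y)]_\R$ has Brownian increments \cite{BG,MQR}.
\item[(P5)] Increasing functionals of $\cH$ are nonnegatively correlated. This is Harris' inequality for the discrete approximations \cite{DV,AKQ}, passed to the limit. The law of $\cH_{0,1}(0,0)$ is unbounded above, and $\PP(\cL_{0,1}(0,0)\ge m)\ge e^{-Cm^{3/2}}$ for $m\ge1$.
\item[(P6)] The processes $\cL_{0,1}(0,\cdot)$ and $\cL_{0,1}(\cdot,0)$ are parabolic Airy$_2$ processes. Such a process is the top curve of a line ensemble. Given the rest of the ensemble, it is on any interval a Brownian bridge conditioned to stay above the second curve \cite{CH}. Its increments on $[0,r]$ have density at most $C_r$ with respect to Brownian motion \cite[Corollary 1.3]{Dau}.
\end{enumerate}

\subsubsection{Main results}
Cut time into the slabs $[(i-1)/N,i/N]$, $i\in\Z$. Every $F\in L^2(\cL)$ has an orthogonal (Hoeffding) decomposition $F=\sum_SF_S$ over finite sets $S$ of slabs. Let $W_k^N(F)=\sum_{|S|=k}\|F_S\|_2^2$. If $F^p$ is the value of $F$ after each slab has been resampled independently with probability $p$, then
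\begin{equation}\label{e:spec}
\Cov(F,F^p)=\sum_{k\ge1}(1-p)^kW^N_k(F).
\end{equation}
The black noise property amounts to $W_1^N(F)\to0$ for all $F$. Our main theorem locates the mass.

\begin{thm}\label{t:main}
For every $F\in L^2(\cL)$,
\begin{equation}\label{e:main}
\lim_{K\to\infty}\limsup_{N\to\infty}\sum_{k\ge1,\ k\notin[N^{1/3}/K,\,KN^{1/3}]}W_k^N(F)=0.
\end{equation}
Equivalently, $\Cov(F,F^{p_N})$ tends to $\Var F$ if $p_NN^{1/3}\to0$, and to $0$ if $p_NN^{1/3}\to\infty$.
\end{thm}

The next result shows that \eqref{e:HP} holds for every $\varrho<1/3$ and fails for $\varrho>1/3$.

\begin{thm}\label{t:var}
Fix $\eta>0$. Let $\eta\le a<b\le1-\eta$, $\epsilon=b-a$ and $X_j=\cL_{0,1}(x_j,y_j)$ for $1\le j\le n$. Then
\[
c\,\epsilon^{4/3}\le\Var\big(\E[X_1\mid\cF_{a,b}]\big)\le C\epsilon^{4/3},
\]
with constants depending only on $\eta$. The upper bound holds for every Lipschitz function of $(X_1,\dots,X_n)$, and for $X_1\cdots X_n$ with an extra factor $\log^{2n-2}(2/\epsilon)$. In these two cases $C$ also depends on the function.
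\end{thm}

The following theorem proves \cite[Conjecture 1.13]{HP}, where $N=\varepsilon^{-3/2}$, for narrow wedge and for continuous initial data. It also covers bounded continuous functionals of the whole sheet.

\begin{thm}\label{t:kpz}
Let $\cH$ be the KPZ sheet, and let $F_N$ be one of the following.
\begin{itemize}
\item $\Phi(\cH^N)$, for a bounded continuous functional $\Phi$.
\item The narrow wedge height $\cH^N_{0,1}(0,0)$.
\item The height $N^{-1/3}\log\int\exp\big(N^{1/3}(h_0(x)+\cH^N_{0,1}(x,0))\big)dx$, for a continuous $h_0\le C(1+|x|)$.
\end{itemize}
Then \eqref{e:main} holds with $W^N_k(F)$ replaced by the squared norm of the $k$th Wiener chaos component of $F_N$.
\end{thm}

For Brownian LPP, take independent two-sided standard Brownian motions indexed by $\Z$. Let them evolve by stationary Ornstein--Uhlenbeck dynamics, so that increments at dynamical times $0$ and $r$ have correlation $e^{-r}$. Let $L^r(\cdot\,;\cdot)$ be the passage times at dynamical time $r$. For $s,t\in n^{-1}\Z$ set
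\[
(\cL_n^\tau)_{s,t}(x,y)=n^{-1/3}\Big(L^{\tau n^{-1/3}}\big((ns+2n^{2/3}x,ns);(nt+2n^{2/3}y,nt)\big)-2n(t-s)-2n^{2/3}(y-x)\Big),
\]
and interpolate linearly. Bhatia \cite[Theorem 1]{Bha} proved that $(\cL^\tau_n)_{\tau\in\R}$ is tight, and that every subsequential limit $(\cL^\tau)$ is stationary and reversible with landscape marginals. He also proved that, for constants $a_0,c>0$ common to all limits,
\begin{equation}\label{e:bha}
c\tau\le\E\big(\cL^\tau_{0,1}(0,0)-\cL^0_{0,1}(0,0)\big)^2\le2\tau,\qquad0<\tau\le a_0.
\end{equation}
We use this theorem only in the proof of the next result.

\begin{thm}\label{t:blpp}
If $\tau_n\to\infty$, then $(\cL_n^0,\cL_n^{\tau_n})$ converges in law to a pair of independent directed landscapes. In particular, the correlation of $L^0((0,0);(n,n))$ and $L^{r_n}((0,0);(n,n))$ tends to $0$ whenever $r_nn^{1/3}\to\infty$. In every subsequential limit, $\cL^0$ and $\cL^\tau$ become independent as $\tau\to\infty$.
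\end{thm}

Our method gives no rate of decorrelation past the threshold. In analogy with \cite{GPS} we expect the following, which we do not prove.

\begin{conj}
For $F=\cL_{0,1}(0,0)$ and $1\le m\le N^{1/3}$, the sum $\sum_{k=1}^mW_k^N(F)$ is of order $mN^{-1/3}$.
\end{conj}

The main idea is as follows. Consider two geodesics whose pasts are noisy copies of each other and whose futures are independent. The covariance that survives the noise is bounded above by the probability that they meet in a given slab, summed over slabs. The same sum bounds from below the covariance that is lost when the noise is increased by a constant factor. So the covariance cannot level off at a positive value. This is in the spirit of the differential inequalities of Tassion and Vanneuville \cite{TV} for percolation. As in \cite{HP}, we isolate one slab between two Airy processes, and use that the landscape decorrelates quickly in space.

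\subsection{Notation}
The constants $C,c>0$ may change from line to line. We write $\ip\cdot\cdot$ for the inner product in $L^2$, and $\Pi$ for the projection onto constants. An \emph{increasing} functional is an $L^2$ limit of bounded continuous functionals that are nondecreasing in the field. For $\psi=(h,g)$ and an Airy sheet $\cS=\cL_{t,t+1}$ we write
\[
F_\psi=\sup_{x,y}\big(h(x)+\cS(x,y)+g(y)\big).
\]
By (P3) and a union bound, there is a variable $\mathfrak C$ with exponential tails such that
\begin{equation}\label{e:log}
|\bar\cS(x,y)|\le\mathfrak C+C\log(2+|x|+|y|)\qquad\text{for all }x,y.
\end{equation}

\subsection{Structure of the Paper}
Section \ref{s:red} derives a general decorrelation criterion from one key estimate. Sections \ref{s:res} and \ref{s:near} bound covariances from above, and Section \ref{s:low} bounds them from below. Section \ref{s:key} proves the key estimate and Theorem \ref{t:var}. Section \ref{s:crit} proves an analogue of \eqref{e:bha} for the landscape and the KPZ sheet. Section \ref{s:proofs} proves the remaining theorems.

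\section{Reducing noise sensitivity to an estimate at a single scale}\label{s:red}

\begin{defn}
Let $(\cL,\cL')$ be an exchangeable pair of directed landscapes whose restrictions to disjoint time intervals are independent. The operator $TG=\E[G(\cL')\mid\cL]$ on $L^2(\cL)$ is a \emph{noise operator} if it is nonnegative definite.

We write $T\succeq T'$ if $T-T'$ is nonnegative definite and $\ip G{(T-T')G'}\ge0$ for all increasing $G,G'$. Such a pair is \emph{$\kappa$-separated at scale $\ell$} if $\ip X{(T-T')X}\ge\kappa\ell^{2/3}$ for every $X=\cL_{s,t}(x,y)$ with $\ell/2\le t-s\le\ell$.
\end{defn}

A noise operator is self-adjoint and satisfies $\Pi\le T\le\Id$. It is the tensor product of its restrictions to consecutive time intervals. Examples are $\Id$, $\Pi$ and $\E[\,\cdot\mid\cF_{a,b}]$, and each of these is $\succeq\Pi$ by (P5).

\begin{prop}[The key estimate]\label{p:key}
For all $\kappa,\delta>0$ there are $C$ and $N_0$ with the following property. If $T\succeq T'$ are $\kappa$-separated at scale $1$, $N\ge N_0$ is an integer and $F=\cL_{0,N}(0,0)$, then
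\[
\ip F{(T'-\Pi)F}\le C\ip F{(T-T')F}+\delta N^{2/3}.
\]
\end{prop}

We prove this in Section \ref{s:key}. To pass to general observables we use an argument of Newman \cite{New}.

\begin{lemm}\label{l:new}
Let $T\succeq\Pi$. Let $\Phi$ be a function of landscape values $X_1,\dots,X_n$ that is $1$-Lipschitz in each variable. Then $\ip\Phi{(T-\Pi)\Phi}\le n\sum_j\ip{X_j}{(T-\Pi)X_j}$.
\end{lemm}
\begin{proof}
Let $\Sigma=\sum_jX_j$. Both $\Sigma\pm\Phi$ are increasing, so $\ip{\Sigma+\Phi}{(T-\Pi)(\Sigma-\Phi)}\ge0$. Thus $\ip\Phi{(T-\Pi)\Phi}\le\ip\Sigma{(T-\Pi)\Sigma}$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\begin{thm}\label{t:crit}
Let $T_1\succeq T_2\succeq\cdots\succeq\Pi$ be noise operators, and write $X^\tau$ for the copy of $X$ in the coupling that defines $T_\tau$. Suppose that there are $a,c,C>0$ such that every $X=\cL_{s,t}(x,y)$ satisfies
\begin{equation}\label{e:window}
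\begin{aligned}
\E(X-X^\tau)^2&\le C\tau(t-s)&&\text{if }\tau(t-s)^{1/3}\le a,\\
\E(X-X^\tau)^2&\ge c(t-s)^{2/3}&&\text{if }\tau(t-s)^{1/3}\ge a.
\end{aligned}
\end{equation}
Then $\ip G{(T_\tau-\Pi)G}\to0$ as $\tau\to\infty$, for every $G\in L^2(\cL)$.
\end{thm}
\begin{proof}
Take $\tau=\lfloor a'N^{1/3}\rfloor$ and $\tau'=\lceil2aN^{1/3}\rceil$. Since $2\ip X{(\Id-T_\tau)X}=\E(X-X^\tau)^2$, we can fix $a'$ so small that $T_\tau\succeq T_{\tau'}$ are $\kappa$-separated at scale $1/N$, with $\kappa$ independent of $N$.

Let $X=\cL_{0,1}(0,0)$ and $f(\tau)=\ip X{(T_\tau-\Pi)X}$. After rescaling, Proposition \ref{p:key} gives
\[
f(\tau')\le C_\delta\big(f(\tau)-f(\tau')\big)+\delta
\]
for large $N$. The function $f$ is nonnegative and decreasing, so its limit is at most $\delta$, and hence is zero. The hypotheses are preserved, up to constants, by the symmetries of $\cL$. So the same holds for every landscape value. Lemma \ref{l:new} extends this to Lipschitz functions of finitely many values, which are dense in $L^2(\cL)$.
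\end{proof}

\section{A spatial resampling inequality for the Airy sheet}\label{s:res}

A \emph{box} is a set $Q=[j,j+1]\times[j',j'+1]$ with $j,j'\in\Z$. Let $d_k(Q)$ be the distance from $k\in\Z$ to the interval with endpoints $j$ and $j'$, and let $\xi_Q=\sup_Q|\bar\cS|$. The next lemma is a variant of the coupling in \cite[Section 3]{HP}. Influences of spatial strips are also central in \cite{GGH}.

\begin{lemm}\label{l:ES}
There are Airy sheets $\cS^k$, $k\in\Z$, with each pair $(\cS,\cS^k)$ exchangeable, such that
\[
\PP(\cS\not\equiv\cS^k\text{ on }Q)\le Ce^{-cd_k(Q)^3}.
\]
Moreover, with $\iota_k(G)=\|G(\cS)-G(\cS^k)\|_2$, all $G,G'\in L^2(\cS)$ satisfy
\[
|\Cov(G,G')|\le\sum_k\iota_k(G)\iota_k(G').
\]
\end{lemm}
\begin{proof}
Rescaled exponential LPP converges to $\cL$ jointly with its geodesics \cite{DV}. Let $\cS_n$ be the prelimiting sheet. Form $\cS_n^k$ by resampling the weights with rescaled spatial position in $[k,k+1)$. Form $\cS_n^{>K}$ by resampling those outside $[-K,K+1)$. The covariance form of the Efron--Stein inequality gives the second claim for $\cS_n$, with the terms $|k|>K$ replaced by one term involving $\cS_n^{>K}$.

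Consider the geodesics from $j-1$ to $j'-1$ and from $j+2$ to $j'+2$, in both environments. Geodesics are ordered, so $\cS_n\equiv\cS^k_n$ on $Q$ unless one of these strays $d_k(Q)-3$ from its straight line. By \cite[Theorem 1.7]{DOV}, this has probability at most $Ce^{-cd_k(Q)^3}$ in the limit. A similar bound holds for $\cS_n^{>K}$.

Take a joint subsequential limit of all these sheets. Equality on $Q$ is a closed condition, which gives the first claim. For fixed $K$, the covariance inequality passes to the limit for bounded continuous $G,G'$, and extends to $L^2$ by density. Finally $\cS^{>K}\to\cS$ in probability and these sheets have the same law. Hence $G(\cS^{>K})\to G(\cS)$ in $L^2$, and the extra term vanishes as $K\to\infty$.
\end{proof}

\begin{lemm}\label{l:inf}
Let $h,g$ be continuous and tend to $-\infty$ at least parabolically. Put $\phi(x,y)=h(x)+g(y)-(x-y)^2$ and $\Gamma_Q=\sup\phi-\sup_Q\phi$. There is a universal $\lambda_0>0$ such that
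\[
\iota_k(F_\psi)\le C\sum_Q\exp\big(-cd_k(Q)^3-\lambda_0\Gamma_Q\big).
\]
\end{lemm}
\begin{proof}
Let the box $Q_*$ contain a maximizer of $\phi$. A maximizer for $F_\psi(\cS)$ can lie in $Q$ only if $\xi_Q+\xi_{Q_*}\ge\Gamma_Q$. Therefore
\[
\big(F_\psi(\cS)-F_\psi(\cS^k)\big)_+\le\sum_Q\big(\xi_Q+\sup\nolimits_Q|\bar\cS^k|\big)\,\one\{\cS\not\equiv\cS^k\text{ on }Q\}\,\one\{\xi_Q+\xi_{Q_*}\ge\Gamma_Q\}.
\]
Apply H\"older's inequality, (P3) and Lemma \ref{l:ES}. The negative part has the same law.
\end{proof}

\section{Estimates on near-maximizers of Airy processes}\label{s:near}

In Sections \ref{s:near}--\ref{s:key} we fix $\eta>0$, take $N$ large, and set $R=N^{2/3}$. Constants may depend on $\eta$. For $t\in[\eta N,(1-\eta)N]$ let
\[
h=\cL_{0,t}(0,\cdot),\qquad\cS=\cL_{t,t+1},\qquad g=\cL_{t+1,N}(\cdot,0),
\]
so that $\cL_{0,N}(0,0)=F_\psi$. With $\phi$ as in Lemma \ref{l:inf}, define
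\[
Y_k=\sup\phi-\phi(k,k),\qquad U_k=\sup_{|x|\le R}\frac{|h(k+x)-h(k)|+|g(k+x)-g(k)|}{(1+|x|)^{3/4}},
\]
and $J_k(\lambda,A)=\exp(-\lambda Y_k+AU_k^{8/5})$. Let $\cK=\{k\in\Z:|k|\le N^{1/100}R\}$. Let $\mathsf G$ be the event that
\[
\Big|h(x)+\frac{x^2}t\Big|+\Big|g(x)+\frac{x^2}{N-t-1}\Big|\le N^{1/3}\Big(N^{1/100}+\frac{|x|}R\Big)\qquad\text{for all }x.
\]
By (P3), $\PP(\mathsf G^c)\le Ce^{-cN^{1/100}}$.

\begin{lemm}\label{l:det}
There is a constant $A_0$ such that the following hold on $\mathsf G$, with $J_k=J_k(\lambda_0,A_0)$. For $k\in\cK$ we have $\iota_k(F_\psi)\le CJ_k$ and
\begin{equation}\label{e:one}
\max\big(h(k+x)-h(k),\,g(k+x)-g(k)\big)\le(1+U_k)(1+|x|)^{3/4}\qquad\text{for all }x\in\R.
\end{equation}
Moreover $\sum_{k\notin\cK}\iota_k(F_\psi)\le e^{-N^{1/3}}$ and $\max_{k\in\cK}J_k\ge c$.
\end{lemm}
\begin{proof}
On $\mathsf G$ the left side of \eqref{e:one} is at most $CN^{1/3+1/50}\le R^{3/4}$. This covers $|x|>R$, and the definition of $U_k$ covers the rest.

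For the box $Q$ with lower corner $(k+j,k+j')$, \eqref{e:one} gives
\[
\Gamma_Q\ge Y_k-2(1+U_k)(2+|j|+|j'|)^{3/4}+\tfrac12(j-j')^2-1.
\]
Also $d_k(Q)+|j-j'|\ge\max(|j|,|j'|)$, and $\sup_{s\geq0}(us^{3/4}-cs^2)=Cu^{8/5}$. Summing in Lemma \ref{l:inf} gives $\iota_k(F_\psi)\le CJ_k$ if $A_0$ is large.

Now let $k\notin\cK$, and let $Q$ have lower corner $(j,j')$. If $\max(|j|,|j'|)\ge|k|/2$, then $\Gamma_Q\ge(j^2+j'^2)/(2N)$ on $\mathsf G$. Otherwise $d_k(Q)\ge|k|/2$. This gives the bound on the sum. It also shows that a maximizer $(x_*,y_*)$ of $\phi$ has $k=\lfloor x_*\rfloor\in\cK$. For this $k$, \eqref{e:one} gives $Y_k\le C(1+U_k^{8/5})$, so $J_k\ge c$ if $A_0$ is large.
\end{proof}

The two exponents that drive the paper come from Brownian motion in a wedge. Put $\nu_1=1$ and $\nu_2=3/2$.

\begin{lemm}\label{l:wedge}
Let $n\in\{1,2\}$, and let $\mathbf B=(B_0,\dots,B_n)$ consist of independent Brownian motions. For $v\ge1$ let $Y=\max_{j\ge1}\sup_{[0,v]}(B_0+B_j)$, and let $U=\sup_{x\ge0}|\mathbf B(x)|/(1+x)^{3/4}$. Then for all $\lambda,A>0$,
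\[
\E\exp\big(-\lambda Y+AU^{8/5}+A|\mathbf B(v)|/\sqrt v\big)\le C_{\lambda,A}\,v^{-\nu_n/2}.
\]
\end{lemm}
\begin{proof}
Write $\nu=\nu_n$. Since $e^{a+b}\le e^{2a}+e^{2b}$, it suffices to show that $\E[\Psi;Y<m]\le C(m/\sqrt v)^\nu$ for $m\ge1$, where $\Psi$ is $e^{A|\mathbf B(v)|/\sqrt v}$ or $e^{AU^{8/5}}$. Both have bounded mean, so we may assume $m\le c\sqrt v$.

After a linear change of coordinates, $\{Y<m\}$ says that a standard planar Brownian motion, started within $Cm$ of the apex of a wedge, stays in the wedge until time $v$. If $n=2$, there is also an independent third coordinate. For $n=1$ the wedge is a half-plane. For $n=2$ the processes $B_0+B_1$ and $B_0+B_2$ have correlation $1/2$, so the angle is $2\pi/3$. In both cases the angle is $\pi/\nu$. From distance $r$ to the apex, the probability of surviving for time $v$ is at most $C(r/\sqrt v)^\nu$, and so is the probability of reaching distance $\sqrt v$ before leaving the wedge \cite{Spi,MP}.

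For the first choice of $\Psi$, use these two bounds and the strong Markov property on reaching distance $\sqrt v$. For the second, let $U_l=2^{1-3l/4}\sup_{x\le2^l}|\mathbf B(x)|$. Then $U\le\sup_{l\ge0}U_l$ and $\PP(U_l>u)\le Ce^{-cu^22^{l/2}}$. We have
\[
\Psi\le e^A+\sum_le^{AU_l^{8/5}}\one\{U_l>1\}.
\]
If $2^l\le v/2$, the Markov property at time $2^l$ bounds the contribution of the $l$th term by
\[
Cv^{-\nu/2}\,\E\big[e^{AU_l^{8/5}}\one\{U_l>1\}(m+|\mathbf B(2^l)|)^\nu\big]\le C(m/\sqrt v)^\nu e^{-c2^{l/2}}.
\]
The remaining terms have total mean at most $Ce^{-c\sqrt v}$.
\end{proof}

\begin{prop}\label{p:mom}
For $\lambda,A>0$, $n\in\{1,2\}$ and $k\in\cK$,
\[
\E\Big[\E\big[J_k(\lambda,A)\mid h\big]^n\Big]\le CR^{-\nu_n}e^{-c|k|/R}.
\]
\end{prop}
\begin{proof}
The left side is the mean of the product of the $J_k$ for the pairs $(h,g_1),\dots,(h,g_n)$, where the $g_j$ are independent copies of $g$. We bound $Y_k$ below by the largest increment of $h+g_j$ from $k$ to a point of $[k-R,k+R]$.

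By (P1), $h(k+x)-h(k)$ has the law of $h(R+x)-h(R)+2(R-k)x/t$, as a process in $x$. The same holds for $g$ with $N-t-1$ in place of $t$. By (P6) we may therefore replace the $n+1$ processes by independent two-sided Brownian motions with drifts, at the cost of a constant. The drifts have a common sign, and their size is of order $\chi R^{-1/2}$, where $\chi=|k-R|/R$. They change $U_k$ by at most $C\chi R^{-1/4}\le1$. The two sides of $k$ are now independent, and after adjusting $\lambda$ and $A$ we can treat them separately.

On the side where the drift is upward, the supremum is at least the driftless supremum $Y$ over $[0,R]$. It is also at least $(c\chi\sqrt R-2|\mathbf B(R)|)_+\ge c\chi-2|\mathbf B(R)|/\sqrt R$. Average these two bounds and apply Lemma \ref{l:wedge}. This side contributes $CR^{-\nu_n/2}e^{-c\chi}$.

On the other side, take the supremum only over $[0,v]$, with $v=R/(1+\chi)^2$. Remove the drift on this interval by Girsanov's theorem. The density is at most $\exp(C|\mathbf B(v)|/\sqrt v)$, so Lemma \ref{l:wedge} gives $CR^{-\nu_n/2}(1+\chi)^{\nu_n}$. Multiply the two bounds.
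\end{proof}

For $M\ge2$ define $\mathsf A_k=\mathsf G\cap\{Y_k\le M,\ 1+U_k\le M\}$ and $w_k(h)=\PP(\mathsf A_k\mid h)$. With $J_k'=J_k(\lambda_0/2,A_0+\lambda_0)$ we have
\begin{equation}\label{e:split}
J_k\one_{\mathsf G}\le C_M\one_{\mathsf A_k}+Ce^{-\lambda_0M/2}J_k'.
\end{equation}

\section{A lower bound on covariances}\label{s:low}

Separation concerns point-to-point values, and we need it for other boundary data. Let $\mathsf P_k=\mathsf P_k(M,L)$ be the set of continuous pairs $\psi=(h,g)$ such that, for all $x,y$,
\begin{gather}
\max\big(h(x)-h(k),\,g(x)-g(k)\big)\le M(1+|x-k|),\label{e:pa}\\
\phi(x,y)\le\phi(k,k)+M-L\log(1+|y-k|).\label{e:pb}
\end{gather}
If $L>2M$ these sets are disjoint, because \eqref{e:pb} makes $k$ the unique integer maximizer of $h+g$.

\begin{prop}\label{p:pin}
Given $M$ and $\kappa$, there are $L>2M$ and $c>0$ with the following property. If $T\succeq T'$ are $\kappa$-separated at scale $1$, then $\ip{F_\psi}{(T-T')F_{\psi'}}\ge c$ for all $k$ and all $\psi,\psi'\in\mathsf P_k$.
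\end{prop}
\begin{proof}
We may take $k=0$ and $\cS=\cL_{0,1}$, and assume that all four functions vanish at $0$. The operator $T-T'$ kills constants and has norm at most $1$. So approximation in $L^2$ up to additive constants is enough.

\step1 Fix $\rho,L_1>0$. Let $\mathsf E$ be the event that $\cL_{0,\beta}(0,0)\ge L_1$ and
\begin{equation}\label{e:flat}
\cL_{0,\beta}(x,z)\le1+|z|-(x-z)^2\qquad\text{for all }x\in\R,\ |z|\ge\rho.
\end{equation}
We claim that $\PP(\mathsf E)>0$ for small $\beta$. The event $\mathsf E_1=\{\cL_{0,\beta}(0,0)\ge L_1\}$ has probability at least $e^{-C\beta^{-1/2}}$ by (P5). A failure of \eqref{e:flat} requires $\bar\cL_{0,\beta}(x,z)\ge1+|z|+(x-z)^2/(2\beta)$. By scaling and (P3), a failure with $|x-z|\ge\rho/2$ has probability at most $Ce^{-c\beta^{-4/3}}$. The event $\mathsf E_2$ of a failure with $|x-z|<\rho/2$ has probability tending to $0$.

Rescale $\cL_{0,\beta}$ to an Airy sheet and apply Lemma \ref{l:ES}. For $|k|\ge\rho\beta^{-2/3}/4$ we have $\iota_k(\one_{\mathsf E_1})\le Ce^{-c|k|^3}$. For the other $k$, a sum over the boxes that determine $\mathsf E_2$ gives $\iota_k(\one_{\mathsf E_2})\le Ce^{-c\beta^{-2}}$. Thus $|\Cov(\one_{\mathsf E_1},\one_{\mathsf E_2})|\le Ce^{-c\beta^{-2}}$. Both errors are negligible next to $\PP(\mathsf E_1)$, which proves the claim.

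\step2 Let $F_h=\sup_x(h(x)+\cS(x,0))$. We show that $\ip{F_h}{(T-T')F_{h'}}\ge c_1(M,\kappa)>0$.

Let $I=[0,\beta]$ and $J=[\beta,1]$ with $\beta\le1/2$, and put $h_1(z)=\sup_x(h(x)+\cL_{0,\beta}(x,z))$. On $\mathsf E$ we have $h_1(0)\ge L_1$, and $h_1(z)\le C_M(1+|z|)$ for $|z|\ge\rho$. Hence $|F_h-\max_{[-\rho,\rho]}h_1-\cL_{\beta,1}(0,0)|$ is at most
\[
\sup_{|z|\le\rho}|\cL_{\beta,1}(z,0)-\cL_{\beta,1}(0,0)|+\Big(\sup_z\big(C_M(1+|z|)+\cL_{\beta,1}(z,0)\big)-\cL_{\beta,1}(0,0)-L_1\Big)_+.
\]
This is as small as we like in $L^2$, uniformly in $\beta$, once $\rho$ is small and $L_1$ is large. Fix such $\rho$ and $L_1$, and then fix $\beta$ by Step 1. Now write
\[
T-T'=(T_I-T'_I)\otimes T_J+T'_I\otimes(T_J-T'_J).
\]
Condition on the two coupled environments in $J$. The functionals are increasing in the environment in $I$, so the first term contributes a nonnegative amount. For the second term, condition on the two $T'$-coupled environments in $I$. The conditional contribution is always nonnegative. By separation it is at least $\kappa/2$ when both environments lie in $\mathsf E$. This has probability $\ip{\one_{\mathsf E}}{T'\one_{\mathsf E}}\ge\PP(\mathsf E)^2$.

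\step3 It remains to approximate $F_\psi$ by $F_h$. By \eqref{e:pa}, $\phi(x,y)\le-|x|$ when $|x|\ge C_M(1+|y|)$. Together with \eqref{e:pb} and \eqref{e:log}, this gives, for large $L$,
\[
h(x)+\cS(x,y)+g(y)\le\mathfrak C+C_M-\log(1+|x|)-\tfrac L2\log(1+|y|).
\]
Also $F_\psi\ge\cS(0,0)$. So $F_\psi$ is bounded in $L^4$, and its maximizer $(X,Y)$ has $X$ tight and $Y\to0$ in probability as $L\to\infty$, uniformly on $\mathsf P_0$. The variable $F_h$ is likewise bounded in $L^4$, with a tight maximizer. Suppose that $|Y|\le\rho'$ and that both maximizers have $|x|\le A$. Then
\[
\Big|F_\psi-\max_{[-\rho',\rho']}g-F_h\Big|\le\sup_{|x|\le A,\,|y|\le\rho'}|\cS(x,y)-\cS(x,0)|.
\]
Take $A$ large, then $\rho'$ small, then $L$ large. The $L^2$ error is then small enough for Step 2 to give the lower bound $c_1/2$.
\end{proof}

We return to the random pair $(h,g)$ of Section \ref{s:near}. Changing only the future, at bounded cost, turns the event $\mathsf A_k$ into $\mathsf P_k$.

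\begin{lemm}\label{l:bump}
For large $N$ and $k\in\cK$ we have $\PP((h,g)\in\mathsf P_k\mid h)\ge c_{M,L}\,w_k(h)$.
\end{lemm}
\begin{proof}
Let $b(y)=4L\big(\log(1+R)-\log(1+|y-k|)\big)_+$. On $\mathsf A_k$ the pair $(h,g+b)$ lies in $\mathsf P_k$. Indeed, \eqref{e:pa} follows from \eqref{e:one}. For $|y-k|\le N^2$, \eqref{e:pb} follows from $Y_k\le M$ and $b(y)-b(k)\le-L\log(1+|y-k|)$. For larger $|y-k|$ it follows from $\mathsf G$.

Apply the Gibbs property (P6) and the Cameron--Martin formula on $[k-R,k+R]$. Adding $b\ge0$ keeps the top curve above the second one. So for every $\Phi\ge0$,
\[
\E\,\Phi(g)\ge\E\Big[\Phi(g+b)\exp\Big(-\frac12\int b'\,dg-\frac14\int b'^2\Big)\Big].
\]
We have $\int b'^2\le CL^2$. On $0<|y-k|<R$ we have $|b''(y)|\le4L(1+|y-k|)^{-2}$, so integration by parts gives $|\int b'\,dg|\le CLU_k$. Thus the exponential is bounded below on $\mathsf A_k$. Take $\Phi(g)=\one\{(h,g)\in\mathsf P_k\}$.
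\end{proof}

\section{Proofs of the key estimate and of Theorem \ref{t:var}}\label{s:key}

Let $(h,h')$ be any coupling of two copies of $h$. Let $g,g'$ be copies of $g$, independent of each other and of $(h,h')$. Put $\psi=(h,g)$ and $\psi'=(h',g')$. Below, $\Cov_\cS$ and the inner products are taken over the slab $[t,t+1]$ only. The event $\mathsf G^c$ contributes a negligible amount by H\"older's inequality, so Lemmas \ref{l:ES} and \ref{l:det} give
\begin{equation}\label{e:up}
\E\Cov_\cS(F_\psi,F_{\psi'})\le C\sum_{k\in\cK}\E\big[J_k\one_{\mathsf G}(\psi)\,J_k\one_{\mathsf G}(\psi')\big]+CN^{-10}.
\end{equation}
If $T\succeq T'$ are $\kappa$-separated at scale $1$, then $\ip{F_\psi}{(T-T')F_{\psi'}}$ is always nonnegative. The sets $\mathsf P_k$ are disjoint, so Proposition \ref{p:pin} and Lemma \ref{l:bump} give
\begin{equation}\label{e:down}
\E\ip{F_\psi}{(T-T')F_{\psi'}}\ge c_{M,\kappa}\sum_{k\in\cK}\E[w_k(h)w_k(h')].
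\end{equation}

\begin{proof}[Proof of Proposition \ref{p:key}]
Index the slabs $[i-1,i]$ by $1\le i\le N$, and use subscripts for restrictions of operators to slabs. Define
\[
a_i=\ip F{T'_{<i}\otimes(\Id-\Pi)_i\otimes\Pi_{>i}\,F},\qquad b_i=\ip F{T'_{<i}\otimes(T-T')_i\otimes\Pi_{>i}\,F}.
\]
We have the telescoping identities
\[
T'-\Pi=\sum_iT'_{<i}\otimes(T'-\Pi)_i\otimes\Pi_{>i},\qquad T-T'=\sum_iT'_{<i}\otimes(T-T')_i\otimes T_{>i}.
\]
Since $T'\le\Id$ and $T\ge\Pi$, and all factors are nonnegative definite, they give
\[
\ip F{(T'-\Pi)F}\le\sum_ia_i,\qquad\sum_ib_i\le\ip F{(T-T')F}.
\]

As $T'\le\Id$, each $a_i$ is at most the second moment of the $i$th martingale increment of $F$. Let $s=\lceil\eta N\rceil$. The variable $\cL_{s,N-s}(0,0)$ does not depend on the first and last $s$ slabs. So these slabs contribute at most $\|F-\cL_{s,N-s}(0,0)\|_2^2$ to $\sum a_i$. By scaling, continuity and (P3), this is at most $\delta N^{2/3}/2$ for small $\eta$.

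For the other slabs, let $(h,h')$ be coupled by $T'$. Then $a_i$ is the left side of \eqref{e:up}, and $b_i$ is the left side of \eqref{e:down}. Insert \eqref{e:split} into \eqref{e:up}, and let $j_k(h)=\E[J_k'\mid h]$. Since $0\le T'\le\Id$,
\[
a_i\le C_M\sum_{k\in\cK}\ip{w_k}{T'w_k}+Ce^{-\lambda_0M}\sum_{k\in\cK}\|j_k\|_2^2+CN^{-10}.
\]
The first sum is at most $C_{M,\kappa}b_i$ by \eqref{e:down}. The second is at most $CR^{-1/2}=CN^{-1/3}$ by Proposition \ref{p:mom} with $n=2$. Sum over $i$, and choose $M$ so that $Ce^{-\lambda_0M}\le\delta/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:var}]
By shear invariance we may take $x_1=y_1=0$. The variance increases with the interval $[a,b]$, so we may assume that $N=1/\epsilon$ is large. By scaling, the variance equals $N^{-2/3}\,\E\Cov_\cS(F_\psi,F_{\psi'})$, where $t=aN$ and $h,h'$ are independent. We must show that this expectation is of order $1/R$.

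The upper bound follows from \eqref{e:up} and Proposition \ref{p:mom} with $n=1$. For the lower bound, Lemma \ref{l:det} gives $\sum_{k\in\cK}\E[J_k\one_{\mathsf G}]\ge c$. By Proposition \ref{p:mom}, the terms with $|k|>AR$ contribute at most $Ce^{-cA}$. So \eqref{e:split} gives $\sum_{|k|\le AR}\PP(\mathsf A_k)\ge c$ once $A$ and $M$ are large. Now apply \eqref{e:down} with $T=\Id$ and $T'=\Pi$. By Cauchy--Schwarz we get the lower bound $c\sum_k\PP(\mathsf A_k)^2\ge c/R$.

For Lipschitz functions, apply Lemma \ref{l:new} to $T=\E[\,\cdot\mid\cF_{a,b}]$. For the product, truncate each factor at $\pm C\log(2/\epsilon)$. By (P3) this changes the product by at most $C\epsilon$ in $L^2$, and the result has Lipschitz constant $C\log^{n-1}(2/\epsilon)$.
\end{proof}

\section{The effect of a critical amount of noise}\label{s:crit}

In this section $\cH$ is either field, and the slabs are $[i-1,i]$. A superscript $p$ means that each slab has been resampled with probability $p$. A superscript $(i)$ means that slab $i$ has been resampled.

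\begin{prop}\label{p:win}
Let $F=\cH_{0,N}(0,0)$. Then $\|F-F^p\|_2\le C(1+\sqrt{pN})$. Moreover, there is $a>0$ such that $\liminf_NN^{-2/3}\,\E(F-F^p)^2>0$ when $p=aN^{-1/3}$.
\end{prop}

The second claim is a stability statement. The influence of one slab must survive the noise in the other slabs. As in \cite{GH,Bha}, we use that near-ties are rare, and that the noise is effectively weaker at smaller scales. We replace their analysis of excursions by the exact mean in (P2), which is also available at positive temperature.

It is convenient to start from a Brownian motion $B$, which is never resampled. Put
\[
h_t(y)=[B+\cH_{0,t}(\cdot,y)]_\R,\qquad g_t=\cH_{t,N}(\cdot,0),\qquad F_B=h_N(0).
\]
The \emph{weight} of a path $\gamma$ ending at $(0,N)$, observed at times $t_1<\dots<t_n$, is
\[
h_{t_1}(\gamma_{t_1})+\sum_j\cH_{t_j,t_{j+1}}(\gamma_{t_j},\gamma_{t_{j+1}})+g_{t_n}(\gamma_{t_n}).
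\]
For an event $E$ about these positions, let $\mu(E)=\exp([\text{weight}]_E-F_B)$. For the KPZ sheet, $\mu$ is the polymer measure. For the landscape it is a max-plus measure, and integrals against it are to be read as suprema. In both cases $\mu$ is monotone and subadditive, with total mass $1$.

\begin{lemm}\label{l:twin}
Let $0\le t<N$.
\begin{enumerate}
\item[(a)] With probability at least $1-C\Delta/\sqrt r$, all the cells $I=[jr/4,(j+1)r/4)$ with $\mu(\gamma_t\in I)\ge e^{-\Delta}$ lie in one interval of length $r$.
\item[(b)] We have $\E\big[1/\max_k\mu(\gamma_t\in[k,k+1))\big]\le C$.
\item[(c)] Let $1\le v\le N-t$, let $m\geq C$, and let $I$ be an interval of length $v^{2/3}$. With probability at least $1-Ce^{-cm}$,
\[
\mu\big(\gamma_{t+v}\in I,\ |\gamma_{t+v}-\gamma_t|>mv^{2/3}\big)\le e^{-m^2v^{1/3}/4}.
\]
\end{enumerate}
\end{lemm}
\begin{proof}
\step1 Let $z_j$ be a standard Gaussian random walk plus arbitrary constants, and let $z^*=\max_jz_j$. We claim that, for integers $m\ge1$ and for $\Delta>0$,
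\begin{equation}\label{e:walk}
\E\#\{j:z_j\ge z^*-m\}\le Cm^2,\qquad\PP\big(\#\{j:z_j\ge z^*-\Delta\}\ge2\big)\le C\Delta.
\end{equation}
It suffices to treat walks of length at most $W$, with $C$ independent of $W$. Let $n(m)<\infty$ be the supremum of the expectation over all such walks and all constants. Split the indices into blocks of length $m^2$, and condition on the steps inside the blocks of one parity. The maxima over these blocks form a sequence of the same type, with step variance at least $m^2$. Hence $n(m)\le2m^2n(1)$.

Let $P_j^+(m)=\PP(\max_{l>j}z_l\le z_j+m)$, and define $P_j^-(m)$ with $l<j$. The expectation in \eqref{e:walk} is $\sum_jP^-_j(m)P^+_j(m)$, and this sum equals $1$ at $m=0$. Let $\Phi$ be the standard normal distribution function. Integrating out the step next to $j$ gives $P_j^\pm(m)=\E\,\Phi(m+V_j^\pm)$ for some variables $V_j^\pm$. Log-concavity of $\Phi$, used separately for $x\ge-m$ and for $x<-m$, gives
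\[
\Phi(x+1)\le Ce^m\Phi(x)+2\Phi(1-m)\Phi(x+m).
\]
Therefore $n(1)\le Ce^{2m}+Ce^m\Phi(1-m)m^2n(1)$. A large fixed $m$ gives $n(1)\le C$, which proves the first bound.

For the second we may assume $\Delta\le1/2$. The leftmost index $j$ with $z_j\ge z^*-\Delta$ satisfies $\max_{l<j}z_l\le z_j$ and $|\max_{l>j}z_l-z_j|\le\Delta$. Since $\Phi(x+\Delta)-\Phi(x-\Delta)\le C\Delta\Phi(x+1)$, the probability is at most $C\Delta\sum_jP_j^-(0)P_j^+(1)\le C\Delta$.

\step2 By (P4), $h_t$ has Brownian increments, and it is independent of $g_t$. Partition $\R$ into cells of length $\ell$, and delete the cells in one residue class modulo $3$. Condition on $g_t$ and on the increments of $h_t$ inside the remaining blocks. The values $[h_t+g_t]_{\text{block}}$ then form a Gaussian walk with step variance $2\ell$, plus constants. If the indices of two cells differ by at least $4$, then for some residue class they lie in different blocks. So (a) follows from the second bound in \eqref{e:walk}.

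For (b), take $\ell=1$ and write $\mu_k=\mu(\gamma_t\in[k,k+1))$. Then $1/\max_k\mu_k\le\sum_k\mu_k/\max_l\mu_l$. The first bound in \eqref{e:walk}, applied to each residue class, bounds the mean of this by $C\sum_mm^2e^{-m}$.

\step3 By (P3) and (P4), with probability at least $1-Ce^{-cm}$ we have
\[
|h_t(x)-h_t(y)|+|\bar\cH_{t,t+v}(x,y)|\le v^{1/3}\big(m+|x-y|v^{-2/3}\big)\qquad\text{for all }y\in I,\ x\in\R.
\]
For each $y\in I$, compare the contributions to $h_{t+v}(y)$ of $|x-y|>mv^{2/3}$ and of $|x-y|\le v^{2/3}$. Because of the term $-(x-y)^2/v$, their ratio is at most $Ce^{v^{1/3}(3m+2-m^2)}$. This proves (c).
\end{proof}

\begin{lemm}\label{l:slab}
Let $F$ be $\cH_{0,N}(0,0)$ or $F_B$, and let $q\ge2$. Then
\[
\sum_{i=1}^N\|F-F^{(i)}\|_q^q\le C_qN,\qquad\|F-F^p\|_q\le C_q(1+\sqrt{pN}).
\]
Moreover $\sum_{i=1}^N\|F_B-F_B^{(i)}\|_2^2\ge cN$ for large $N$.
\end{lemm}
\begin{proof}
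The upper bounds use a lattice animal count, in the manner of Kesten \cite{Kes}. Let $\gamma$ be the polymer or the geodesic for $F$, with quenched law $P_\omega$. Let $k_i=\lfloor\gamma_i\rfloor$ and $\delta_i=k_i-k_{i-1}$. Let $\xi_i$ be the supremum of $|\bar\cH_{i-1,i}|$ on the box with lower corner $(k_{i-1},k_i)$.

\step1 For a sequence $\mathbf k$ let $S(\mathbf k)=\sup_{[k_0,k_0+1]}B+\sum_i(\xi_i+1-\delta_i^2/2)$, omitting the first term in the point-to-point case. For both fields $P_\omega(\mathbf k)\le e^{\lambda(S(\mathbf k)-F)}$ for $0<\lambda\le1$. Take $\lambda$ small. By (P3), independence of the slabs and $|k_0|\le\sum_i|\delta_i|$, summing over $\mathbf k$ gives $\E\exp(\lambda F+\frac\lambda4\sum_i\delta_i^2)\le C^N$. Since $\E F\ge-CN$, Jensen's inequality gives $\E\sum_i\delta_i^2\le CN$.

Let $\pi=Ce^{-cm}<1$ be the bound in (P3), and put $\theta=\pi^{1/6}$. Let $\Lambda$ be the set of triples $(i,k_{i-1},k_i)$ with $\xi_i>m$. Let $V(\Lambda)\le\sum_i|\delta_i|$ be the total variation of the positions listed in $\Lambda$, read backward from $k_N=0$. For a fixed set $\Lambda_0$ we have $\PP(\Lambda=\Lambda_0)\le\pi^{|\Lambda_0|}$. Hence
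\[
\E\big[\pi^{-|\Lambda|/2}e^{-\theta V(\Lambda)}\big]\le\sum_{\Lambda_0}\pi^{|\Lambda_0|/2}e^{-\theta V(\Lambda_0)}\le\big(1+\pi^{1/2}(3/\theta)^2\big)^N\le e^{9\theta N}.
\]
By Jensen's inequality, $\E|\Lambda|\le C\theta N$ for large $m$. Thus $\E\sum_i\xi_i^q\le C_qN$.

\step2 Let $\xi_i'$ be the analogue of $\xi_i$ for the new slab, on the same box. It has the tails in (P3), because the new slab is independent of $\gamma$. By Jensen's inequality, $F-F^{(i)}$ is at most the $P_\omega$-mean of $\xi_i+\xi_i'$. Symmetry of $F-F^{(i)}$ now gives the first bound.

Given the set $\mathcal Z$ of resampled slabs, Burkholder's inequality bounds $\|F-F^p\|_q^2$ by $C_q\sum_{i\in\mathcal Z}\|F-F^{(i)}\|_q^2$. Averaging over $\mathcal Z$ with Rosenthal's inequality gives $\|F-F^p\|_q^q\le C_q((pN)^{q/2}+pN)$, which is the second bound.

\step3 By Lemma \ref{l:twin}(b), with probability at least $3/4$ some value of $k_i$ has $P_\omega$-mass at least $c_1$. (For the geodesic this is trivial.) By Step 1 there is a constant $m$ such that, for at least half of the $i$, we have $P_\omega(|\delta_i|>m\text{ or }\xi_i>m)\le c_1/2$ with probability at least $3/4$. On both events, some box $Q$ has $P_\omega$-mass at least $c_2>0$ and $\sup_Q|\bar\cH_{i-1,i}|\le m$. Writing $\cH'$ for the new slab, we then have
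\[
F_B^{(i)}-F_B\ge\log c_2-m+\inf\nolimits_Q\bar\cH'_{i-1,i}.
\]
The infimum exceeds any given level with positive probability. Indeed, this holds on a small enough square by (P5) and continuity, and then on $Q$ by stationarity and positive correlation. So $F_B^{(i)}-F_B\ge1$ with probability bounded below.
\end{proof}

\begin{lemm}\label{l:stab}
Let $p=aN^{-1/3}$, with $a$ small and $N\ge N_0(a)$. Take integers $N^{1/4}\le u<i\le N$, and put $\sigma=(pu^{1/3})^{1/2}$. Environment $0$ is the original one. Environment $1$ is obtained by resampling, with probability $p$, each slab $j\ge1$ with $i-2u<j\le i-u$. Let $F_0,F_1$ be the two values of $F_B$. Using the same new slab $i$ in both, set $\square=(F_0-F_0^{(i)})-(F_1-F_1^{(i)})$. Then
\[
\PP(|\square|>N^{-1/100})\le C\sigma^c,
\]
where $C$ and $c$ do not depend on $a$.
\end{lemm}
\begin{proof}
Put $\Theta=N^{1/100}$ and
\[
\sigma_*=\Theta u^{-1/3},\qquad\sigma_0=\sigma^{1/2},\qquad\sigma_{l+1}=\max(\sigma_l^{3/2},\sigma_*),\qquad\Delta_l=\sigma_lu^{1/3},\qquad\Lambda_l=N^{2/3}/\sigma_l.
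\]
For large $N$ we have $\sigma\ge N^{-1/7}$, $\sigma_*\le\sigma_0\le a^{1/4}$ and $N/u\le\sigma^{-6}$. The first index $l_*$ with $\sigma_{l_*}=\sigma_*$ is $O(\log\log N)$. Let $\mu^0,\mu^1$ belong to the two environments. For each $t\le i-u/2$, Lemma \ref{l:twin}(c) with $t+v=N$ shows that, outside probability $C\sigma_l$, both satisfy
\begin{equation}\label{e:loc}
\mu(|\gamma_t|>\Lambda_l)\le e^{-u^{1/3}}.
\end{equation}

Say that $\mathsf C(t,\Delta,\varepsilon)$ holds if $\mu^1(E)\le e^\Delta\mu^0(E)+\varepsilon$ and $\mu^0(E)\le e^\Delta\mu^1(E)+\varepsilon$ for all events $E$ about the path from time $t$ on. We use the following observation for $t\ge i-u$, when the environments agree after time $t$. Let $G$ be an event about the path up to time $t$ whose complement has mass at most $\varepsilon\le1/2$ for both $\mu^0$ and $\mu^1$. Suppose that the time-$t$ marginals of $\mu^0(\cdot\cap G)$ and $\mu^1(\cdot\cap G)$ have densities whose ratio is within $e^{\pm\theta}$ of a constant. Normalizing these marginals shows that $\mathsf C(t,2\theta+2\varepsilon,\varepsilon)$ holds.

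\step1 We show that $\mathsf C(i-u,\Delta_0,\varepsilon_0)$ holds with $\varepsilon_0=e^{-11\Theta}$, outside probability $C\sigma$. Let $h^0,h^1$ be the two profiles at time $i-u$. By (P4) and Lemma \ref{l:slab}, applied to at most $u$ slabs, every $y$ satisfies
\[
\|h^0(y)-h^1(y)\|_q\le C_q(1+\sigma u^{1/3})\le C_q\sigma^{1/20}\Delta_0.
\]
Take a net of mesh $\sigma^2u^{2/3}$ in $[-\Lambda_0,\Lambda_0]$. It has at most $\sigma^{-7}$ points. Use Markov's inequality with large $q$ on the net, and Brownian estimates between its points. We find that $|h^0-h^1|\le\Delta_0/3$ on $[-\Lambda_0,\Lambda_0]$ outside probability $C\sigma$. Apply the observation with $G=\{|\gamma_{i-u}|\le\Lambda_0\}$, using \eqref{e:loc} at a small enough failure probability, as Lemma \ref{l:twin}(c) allows.

\step2 Let $s_0=i-u$, $s_{l+1}=s_l+2^{-l-2}u$ and $\varepsilon_{l+1}=2(\varepsilon_l+e^{-11\Theta})$. For $l\le l_*$ we show that, outside probability $C\sigma_l^{1/20}$,
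\begin{equation}\label{e:contr}
\mathsf C(s_l,\Delta_l,\varepsilon_l)\quad\text{implies}\quad\mathsf C(s_{l+1},\sigma_l^{3/2}u^{1/3},\varepsilon_{l+1}).
\end{equation}
Divide $[s_l,s_{l+1}]$ by equally spaced times $t_0,\dots,t_{60}$. The spacing $v$ satisfies $v\ge c\sigma_l^{1/10}u$ and $v\ge u(\log N)^{-C}$. Put
\[
r=\sigma_l^{19/10}u^{2/3},\qquad\rho=\sigma_l^{-1/10}u^{2/3},\qquad\theta=\tfrac13\sigma_l^{3/2}u^{1/3}.
\]
Apply Lemma \ref{l:twin}(a) with $\Delta=20\Delta_l$, and use \eqref{e:loc}. Outside probability $C\sigma_l^{1/20}$ there are intervals $W_j$ of length $r$ with
\[
\mu^0(\gamma_{t_j}\notin W_j)\le CNe^{-20\Delta_l}+e^{-u^{1/3}}\le e^{-12\Delta_l}.
\]
By hypothesis, $\mu^1(\gamma_{t_j}\notin W_j)\le\varepsilon_l+e^{-11\Theta}$. Next apply Lemma \ref{l:twin}(c) to $\sigma_l^{-C}$ intervals covering $[-\Lambda_l,\Lambda_l]$. Outside probability $C\sigma_l$, consecutive $W_j$ are within distance $\rho$ of each other, and $W_0$ meets $[-\Lambda_l,\Lambda_l]$.

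Each $W_j$ lies in an interval $[nr,(n+2)r]$ with $n\in\Z$. There are at most $C(\Lambda_l/r)(C\rho/r)^{60}$ possible chains of such intervals. For a fixed chain, the $60$ quadrangles of the $\cH_{t_{j-1},t_j}$ between consecutive intervals are independent. By (P2), each exceeds $\theta$ with probability at most $8r^2/(v\theta)$. So the probability that they all exceed $\theta$ for some chain is at most
\[
C\frac{\Lambda_l}r\Big(\frac{C\rho r}{v\theta}\Big)^{60}\le C\sigma_l^{-11}\big(\sigma_l^{1/5}\big)^{60}=C\sigma_l.
\]
Outside this event, there is a $j$ such that on $W_{j-1}\times W_j$ the function $\cH_{t_{j-1},t_j}(x,y)$ equals a function of $x$, plus a function of $y$, plus an error in $[0,\theta]$. The observation then applies at time $t_j$, with $G=\{\gamma_{t_{j-1}}\in W_{j-1},\ \gamma_{t_j}\in W_j\}$. This proves \eqref{e:contr}.

\step3 Iterate \eqref{e:contr} up to $l=l_*$. We have $\sigma_*^{3/2}u^{1/3}\le N^{-1/40}$ and $\varepsilon_{l_*+1}\le e^{-10\Theta}$. So $\mathsf C(i-1,N^{-1/40},e^{-10\Theta})$ holds outside probability $C\sigma^c$.

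Let $f=\exp\big((\cH'_{i-1,i}-\cH_{i-1,i})(\gamma_{i-1},\gamma_i)\big)$, where $\cH'$ is the new slab. Then $\exp(F_j^{(i)}-F_j)=\mu^j(f)$ for $j=0,1$. Let $G=\{|\gamma_{i-1}|,|\gamma_i|\le N\}$. By (P3) and Lemma \ref{l:twin}(c), outside probability $Ce^{-N^c}$ we have $e^{-\Theta}\le f\le e^\Theta$ on $G$, and $G^c$ has mass at most $e^{-\Theta}$ in all four environments. Thus $\mu^j(f)=(1+O(e^{-\Theta}))\mu^j(f\one_G)$, and
\[
\tfrac12e^{-\Theta}\le\mu^j(f\one_G)\le\exp(N^{-1/40})\,\mu^{1-j}(f\one_G)+e^{-9\Theta}.
\]
Hence $|\square|\le N^{-1/40}+O(e^{-\Theta})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:win}]
The first claim is in Lemma \ref{l:slab}. For the second, let $\Pi_i$ integrate out slab $i$. Put $T_i=(1-p)\Id+p\Pi_i$, $T_A=\prod_{j\in A}T_j$ and $D_i=(\Id-\Pi_i)F_B$. Telescoping gives
\[
\tfrac12\E(F_B-F_B^p)^2=p\sum_i\ip{D_i}{T_{<i}D_i}.
\]
We have $\Id-T_{<i}\le\sum_u(\Id-T_{A_u})$, where $u$ runs over the powers of $2$ below $i$, and $A_u=\{j\ge1:i-2u<j\le i-u\}$. The terms with $u<N^{1/4}$ cost at most $2pN^{1/4}\|D_i\|_2^2$. For the others, Lemma \ref{l:stab} and Cauchy--Schwarz give
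\[
\ip{D_i}{(\Id-T_{A_u})D_i}=\tfrac14\|\square\|_2^2\le N^{-1/50}+C\big(a(u/N)^{1/3}\big)^c\|F_B-F_B^{(i)}\|_4^2.
\]
Sum over $u$ and $i$, and use Lemma \ref{l:slab}. We get $\sum_i\ip{D_i}{T_{<i}D_i}\ge(c-Ca^c-o(1))N$. For small fixed $a$, this shows that $\liminf N^{-2/3}\E(F_B-F_B^p)^2>0$.

Suppose that $N^{-1/3}\|F-F^p\|_2\to0$ along a subsequence. By shear invariance and tightness, the rescaled profiles $\cH^N_{0,1}(\cdot,0)$ before and after resampling then differ by $o(1)$ in probability, locally uniformly. By Lemma \ref{l:twin}(c), it follows that $N^{-1/3}(F_B-F_B^p)\to0$ in probability. This sequence is bounded in $L^4$ by Lemma \ref{l:slab}, so it tends to $0$ in $L^2$. That is a contradiction.
\end{proof}

\section{Proofs of the main results: Theorems \ref{t:main}, \ref{t:kpz} and \ref{t:blpp}}\label{s:proofs}

Let $\cH^{N,p}$ be the rescaling of $\cH$ after each unit slab has been resampled with probability $p$.

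\begin{prop}\label{p:both}
For both fields, $(\cH^N,\cH^{N,p_N})$ converges in law to $(\cL,\cL)$ if $p_NN^{1/3}\to0$. It converges to a pair of independent landscapes if $p_NN^{1/3}\to\infty$.
\end{prop}
\begin{proof}
The pairs are tight, and their limit points are continuous, so we may round times to multiples of $1/N$. The first claim then follows from the upper bound in Proposition \ref{p:win} and shear invariance.

For the second, take any subsequence. Pass to a further one along which $(\cH^N,\cH^{N,\tau N^{-1/3}})$ converges for every integer $\tau\ge1$, and let $T_\tau$ be the operators of the limits. The prelimiting operators $T^{(p)}=\bigotimes_i((1-p)\Id+p\Pi_i)$ are nonnegative definite. For $p<p'\le1$ they satisfy
\[
T^{(p)}-T^{(p')}=(p'-p)\sum_iT^{(p')}_{<i}\otimes(\Id-\Pi_i)\otimes T^{(p)}_{>i}.
\]
Each term is nonnegative definite, and by (P5) it is nonnegative on pairs of increasing functionals. These properties pass to the limit. So does independence on time intervals at positive distance, and continuity extends it to adjacent intervals. Hence the $T_\tau$ are noise operators with $T_1\succeq T_2\succeq\cdots\succeq\Pi$.

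Condition \eqref{e:window} follows from Proposition \ref{p:win}, applied to about $N(t-s)$ slabs. Here we use shear invariance, monotonicity in $p$, and the uniform integrability given by (P3). For bounded continuous $\Phi$ and every $\tau$, monotonicity in $p$ gives
\[
0\le\limsup_N\Cov\big(\Phi(\cH^N),\Phi(\cH^{N,p_N})\big)\le\ip\Phi{(T_\tau-\Pi)\Phi}.
\]
The right side tends to $0$ by Theorem \ref{t:crit}. The covariance is a nonnegative definite form, so it also tends to $0$ for two different functionals. This is asymptotic independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For the landscape, $(\cH^N,\cH^{N,p})$ has the law of $\cL$ together with its copy in which slabs of width $1/N$ are resampled. Proposition \ref{p:both} gives the covariance statements for bounded continuous $F$. They extend to $L^2$ by density. They are equivalent to \eqref{e:main} by \eqref{e:spec}, on taking $p=KN^{-1/3}$ and $p=N^{-1/3}/K$.
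\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kpz}]
By (P3) and tightness, the third variable differs from $\sup_x(h_0(x)+\cH^N_{0,1}(x,0))$ by $o(1)$ in $L^2$. This supremum and the narrow wedge height are approximated in $L^2$ by bounded continuous functionals of $\cH^N$, uniformly in $N$. So it suffices to treat $\Phi(\cH^N)$.

The $k$th chaos is a direct sum of tensor products of slab chaoses, each involving between $1$ and $k$ slabs. So the mass in chaos orders $1,\dots,m$ is at most the mass in Hoeffding levels $1,\dots,m$. Proposition \ref{p:both} and \eqref{e:spec} thus control the orders below $N^{1/3}/K$.

For the high orders, let $\nabla$ be the Malliavin derivative. We claim that $\E\|\nabla\cH_{0,v}(0,0)\|^2\le Cv$ for large $v$. Let $Z^\beta_v$ be $Z_{0,v}(0,0)$ with $\xi$ replaced by $\beta\xi$. It has all positive and negative moments \cite{AJRS}, and $\beta\partial_\beta Z^\beta_v$ is the number operator applied to $Z_v^\beta$. Also $Z^\beta_v$ has the law of $\beta^2Z^1_{\beta^4v}$. Gaussian integration by parts gives
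\[
\E\|\nabla\log Z^1_v\|^2=-\partial_\beta\E\log Z_v^\beta\big|_{\beta=1}=-2-4v\,\partial_v\E\log Z_v^1.
\]
By \cite{ACQ,BoG}, $\cH_{0,v}(0,0)$ plus an independent Gumbel variable has, up to an additive constant, the law of $\max_j(v^{1/3}\mathfrak a_j+\mathfrak l_j)$. Here $(\mathfrak a_j)$ is the Airy point process, and the $\mathfrak l_j$ are independent logistic variables. So $\E\cH_{0,v}(0,0)$ is a convex function of $v^{1/3}$. It is $O(v^{1/3})$ by (P3), so its derivative in $v$ is bounded for large $v$. This proves the claim.

Now run the Ornstein--Uhlenbeck dynamics on $\xi$ for a time $r_N=o(N^{-1/3})$. By the claim and shear invariance, each value of $\cH^N$ changes in mean square by $O(r_NN^{1/3})=o(1)$. By tightness, $\Phi(\cH^N)$ changes by $o(1)$ in $L^2$. The $k$th chaos is damped by $e^{-kr_N}$, so this controls the orders above $KN^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:blpp}]
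Let $(\cL^\tau)$ be a subsequential limit, and let $T_\tau$ be the operator of $(\cL^0,\cL^\tau)$. The rows evolve independently, and passage times are increasing in the Brownian increments. The Ornstein--Uhlenbeck semigroup $P_r$ is nonnegative definite and decreasing in $r$. For smooth increasing $G,G'$ we have $-\partial_r\ip G{P_rG'}=e^{-r}\E\ip{\nabla G}{P_r\nabla G'}\ge0$. As in Proposition \ref{p:both}, the $T_\tau$ are therefore noise operators with $T_\tau\succeq T_{\tau'}\succeq\Pi$ for $\tau<\tau'$.

By Brownian scaling, a passage time with horizontal span $w$ and vertical span $m$ has the law of $\sqrt{w/m}\,L^r((0,0);(m,m))$, jointly in $r$. Take $m\sim n(t-s)$ and $w/m\to1$. We see that $(t-s)^{-1/3}(\cL^\tau-\cL^0)_{s,t}(x,y)$ has the law of the increment in \eqref{e:bha} at time $\tau(t-s)^{1/3}$, for some subsequential limit. So \eqref{e:bha} and monotonicity give \eqref{e:window} with $a=a_0$, and Theorem \ref{t:crit} gives the last claim.

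The first claim follows by monotonicity in $\tau$, exactly as in Proposition \ref{p:both}. The variables $n^{-1/3}(L^0((0,0);(n,n))-2n)$ are bounded in $L^4$ \cite{LR} and have a nondegenerate limit. So the correlation tends to $0$.
\end{proof}

\end{document}
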